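# Hyperscaling and the Equation of State of the Sub-Ohmic Spin-Boson Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the zero-temperature equation of state near the localization transition of the spin-boson model with bath spectral density $f(\omega)\propto\omega^s$, for every $1/2<s<1$. The derivation is rigorous and needs no small parameter. It combines an exact flow inequality for the free energy with the Lee–Yang theorem, and shows that the Gaussian fixed point is unstable at all couplings when $s>1/2$. We obtain the exponent $\delta=(1+s)/(1-s)$, the law $\chi\asymp T^{-s}$ at the critical coupling, and Widom's scaling relation in the localized phase. For all $0<s<1$ we also show that the transition is continuous and that $\lambda_c^2\asymp\Delta^{1-s}$.

## I. Introduction

A two-level system coupled to a bath of oscillators is the simplest setting in which dissipation drives a quantum phase transition [1]. At zero temperature the spin localizes once its coupling $\lambda$ to the bath exceeds a critical value $\lambda_c$. The nature of the transition depends on the exponent $s$ of the bath spectral density:

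- In the ohmic case, $s=1$, the order parameter jumps at $\lambda_c$ [2–4].
- For $s<1/2$ the exponents take their mean-field values. For the corresponding lattice Ising chain this is a theorem [5,6].
- For $1/2<s<1$ an interacting fixed point is expected [7]. The hyperscaling hypothesis then predicts $\delta=(1+s)/(1-s)$ and a critical susceptibility proportional to $T^{-s}$ [8], in agreement with simulations [9].

Vasin, Remizov and Elistratov [10] studied the model with a one-loop renormalization group (RG) for Majorana fields. They estimated $\lambda_c^2\propto\Delta^{1-s}$, $1/\delta\approx(1-s)/(1+s)$ and $\beta\approx1-s$, and located the onset of mean-field behaviour by extrapolating from $s=1$ to $s=1/2$. Perturbation theory for this universality class has since reached eight loops [11]. These calculations take the interacting fixed point as given.

Much less has been proved. The existence of the transition is known [3,12,13]. Rigorous RG methods reach the non-classical regime for weakly coupled long-range $\varphi^4$ models with $s-1/2$ small [14]. The inequality $\delta\ge(1+s)/(1-s)$ is of the classical Buckingham–Gunton–Fisher type [15]. The reverse inequality is the content of hyperscaling. To our knowledge it has not been proved for the spin-boson model or for the long-range Ising chain.

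Two recent results on other models come closest. Hutchcroft [16] proved hyperscaling for long-range percolation. Li, Mei and Xia [17] proved the relation between $\delta$ and $\eta$ for the nearest-neighbour Ising model on $\mathbb Z^3$, assuming that $\eta$ exists, with the help of a random-current inequality of Huang. Their estimates may offer another route to the critical isotherm, but we do not use them.

In this work we prove hyperscaling for all $1/2<s<1$, at the critical point and on both sides of it. From Ref. [16] we borrow the progressive removal of the long-range tail and the strategy of showing that mean-field behaviour is inconsistent. The flow we use is an inequality version of Wetterich's equation [18], with an error term in the spirit of Lebowitz and Penrose [19]. The Lee–Yang property has been used before to control hierarchical RG flows [20]. The new step is to turn it into a closed RG inequality for the equation of state.

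## II. Model

We use the Hamiltonian of Ref. [10], with Pauli matrices:

$$\mathcal H=-\Delta\sigma_z-(\lambda X+h)\sigma_x+\mathcal H_X .\tag{1}$$

The cutoff frequency is set to one, $0<\Delta\le1$ and $0<s<1$. The spectral density of the bath field $X$ satisfies $f(\omega)\asymp\omega^s$ on $(0,1]$ and vanishes for $\omega>1$. Here $\asymp$ means that the ratio of the two sides lies between positive constants. Then

$$K(t)=\lambda^2\int_0^1 f(\omega)e^{-\omega|t|}\,d\omega\asymp\lambda^2(1+|t|)^{-1-s}.\tag{2}$$

At temperature $T$ the bath can be integrated out exactly [3,12]. The partition function $Z_T$ becomes an integral over paths $\sigma(t)=\pm1$ on a ring of length $1/T$. A path with $n$ flips has weight

$$\Delta^n\exp\Big[\tfrac12\iint K_T(t-t')\sigma(t)\sigma(t')\,dt\,dt'+hM\Big],\tag{3}$$

where $M=\int\sigma\,dt$ and $K_T(t)=\sum_{k\in\mathbb Z}K(t+k/T)$.

This measure is the limit of ferromagnetic Ising rings with spacing $\varepsilon\to0$. They have pair couplings $\varepsilon^2K_T$, an extra nearest-neighbour coupling $\frac12\ln(1/\varepsilon\Delta)$, and field $\varepsilon h$. Write $m_T=\langle\sigma\rangle$ and $\chi_T=\partial_hm_T$. Three classical theorems pass to the limit:

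- **(G)** For $h\ge0$, spin correlations increase with the couplings and with $h$, and $\langle\sigma(t)\sigma(t')\rangle\ge m_T^2$ [21].
- **(GHS)** $m_T$ is concave in $h\ge0$ [22].
- **(LY)** $Z_T(h)=Z_T(0)\prod_j(1+h^2/\theta_j^2)$ with real $\theta_j$ [23].

Let $m=\langle\sigma_x\rangle$ and $\chi=\partial_hm$ be the limits as $T\to0$ at fixed $h>0$. As $h$ runs over $(0,\infty)$, $m$ increases smoothly from the order parameter $m_*$ to $1$ (Appendix A). We may therefore use $m$ or $y=m^2$ as the independent variable. Define

$$\mu=\frac hm,\qquad \mu_*=\lim_{h\downarrow0}\mu,\qquad y_*=m_*^2,\qquad\kappa=\frac s{1-s},$$

and $\lambda_c=\sup\{\lambda\ge0:m_*=0\}$. In the delocalized phase $\mu_*$ is the inverse zero-field susceptibility.

**Theorem.**

**(i)** For $0<s<1$, $\lambda_c^2\asymp\Delta^{1-s}$, with constants depending only on $f$. Moreover $m_*(\lambda_c)=0$, and $\mu_*=0$ for $\lambda\ge\lambda_c$.

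**(ii)** For $1/2<s<1$, uniformly for $\lambda$ near $\lambda_c$ and small $h>0$,

$$\frac1\chi\asymp\mu_*+m^{2s/(1-s)},\qquad h\asymp(m-m_*)\big(\mu_*+m^{2s/(1-s)}\big).\tag{4}$$

In particular, $m\asymp h^{(1-s)/(1+s)}$ at $\lambda=\lambda_c$, and $\chi(0^+)\asymp m_*^{-2s/(1-s)}$ as $\lambda\downarrow\lambda_c$.

**(iii)** For $1/2<s<1$, $\lambda=\lambda_c$, $h=0$ and $T\le1$, we have $\chi_T\asymp T^{-s}$. The Binder cumulant of $M$ stays bounded away from zero.

**(iv)** Let $\lambda=\lambda_c$ and let $h$ be small. For $s=1/2$, $ch^{1/3}\le m\le Ch^{1/3}|\ln h|^{4/3}$. For $s<1/2$, $m\le Ch^{1/3}$.

Throughout, $c$ and $C$ are positive constants whose values may change from line to line. In (ii)–(iv) they may depend on $f$ and $\Delta$.

## III. Transition between localized and delocalized states

Call a kernel *admissible with amplitude* $a>0$ if it is even, continuous, $O(|t|^{-1-s})$, and at least $a(1+|t|)^{-1-s}$. The weight (3) and the three properties above make sense for every such kernel. The kernel (2) is admissible with $a\asymp\lambda^2$.

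We remove part of the tail of $K$, starting from the longest times. For $0<\rho\le a$ put

$$W(\rho)=\tfrac12(\rho/a)^{1/s},\qquad w_\rho(t)=W(\rho)\,\mathbf 1\{|t|\le1/(2W(\rho))\}.$$

Each $w_\rho$ has integral one. For $0\le R\le a$ let

$$K_R(t)=K(t)-\int_0^Rw_\rho(t)\,d\rho=K(t)-\frac{as}{2(1+s)}\max\{|t|,(a/R)^{1/s}\}^{-1-s}.\tag{5}$$

Since $\max(|t|,1)\ge(1+|t|)/2$, the kernel $K_R$ is admissible with amplitude $a'=a[1-s2^s/(1+s)]>0$. A subscript $R$ or $\rho$ refers to this modified model at $T=0$. By (G) and (GHS), $\mu_R(y)$ is nondecreasing in both $R$ and $y$, and $\chi_R\le1/\mu_R$.

Let $p_R(h)=\lim_{T\to0}T\ln Z_T$ for the kernel $K_R$, and define

$$\Gamma_R(m)=\sup_h\,[hm-p_R(h)],\qquad F_R(y)=2\Gamma_R(\sqrt y).$$

Then $\Gamma_R'=h_R$, $\Gamma_R''=1/\chi_R$ and $F_R'=\mu_R$. Appendix A derives the following flow inequality. For $R<R'$ and $y_*(R)<y<1$,

$$0\le F_{R'}(y)-F_R(y)-(R'-R)\,y\le\int_R^{R'}W(\rho)\,\chi_\rho(y)\,d\rho .\tag{6}$$

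Thus the removed couplings act as a mean field, up to an error. The first lemma bounds this error by the inverse of their shortest range.

**Lemma 1.** Let $C_1=8/(1-2^{-1/\kappa})$. If $0<R\le a$ and $y_*+C_1W(R)/R<y<1$, then

$$\mu_R(y)\ge R/2,\qquad 0\le F_R(y)-F_0(y)-Ry\le2W(R).$$

Next write $z=y-y_*$ and define the dimensionless running coupling

$$g(z)=\mu(y_*+z)/z^{\kappa}.$$

**Lemma 2 (RG inequality).** Fix $0<\epsilon\le1$ and put $\zeta=(1-s)/(1+2s)$. There are positive $g_0$ and $C$, depending only on $s$, $a$ and $\epsilon$, with the following property. If $z\ge\epsilon y$ and $g(z)\le g_0$, then $y_*+2z<1$ and

$$g(2z)\le2^{1-\kappa}\,g(z)\,\big[1+Cg(z)^\zeta\big].\tag{7}$$

Both lemmas are proved in Appendix B. The idea behind (7) is as follows. When $g$ is small, $R$ can be chosen much larger than $\mu$ while the error $W(R)$ stays much smaller than $\mu z$. Then $\mu_R\approx R+\mu$ is nearly constant. In that situation (LY) forbids $\mu_R-R$ from growing faster than linearly in $z$.

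Decreasing $z$ means moving to the infrared. For $\kappa>1$, that is $s>1/2$, Eq. (7) says that a small $g$ must grow in that direction. Iteration gives the main estimate.

**Proposition.** For $z\ge\epsilon y$, with $c$ depending only on $s$, $a$ and $\epsilon$,

$$\mu(y)\ge c\times\begin{cases}z^{\kappa},&s>1/2,\\ z/\ln^4(2/z),&s=1/2,\\ z,&s<1/2.\end{cases}\tag{8}$$

*Proof.* Put $v(z)=\mu(y_*+z)/z=g(z)z^{\kappa-1}$. If $g(z)\le g_0$, then (7) and $(1+x)^{-\zeta}\ge1-x$ give

$$v(z)^{-\zeta}\le v(2z)^{-\zeta}+Cz^{(1-\kappa)\zeta}.$$

If $g(z)>g_0$, then directly $v(z)^{-\zeta}\le g_0^{-\zeta}z^{(1-\kappa)\zeta}$. Doubling $z$ preserves the condition $z\ge\epsilon y$. Since $y<1$, the second case must occur after finitely many doublings. Hence

$$v(z)^{-\zeta}\le C\sum_{n\ge0:\ 2^nz<1}(2^nz)^{(1-\kappa)\zeta}.$$

The sum is $O(z^{(1-\kappa)\zeta})$ for $\kappa>1$ and $O(1)$ for $\kappa<1$. For $\kappa=1$ it is $O(\ln(2/z))$, and $\zeta=1/4$. ∎

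Bounds in the opposite direction come from the Simon–Lieb inequality. Appendix D shows that, for $h\ge0$ and $0<\ell\le1/T$,

$$\chi_T(h)+\ell\,m_T(h)^2\ge\big[\mu_*+2/\ell+C\lambda^2\ell^{-s}\big]^{-1}.\tag{9}$$

For $\lambda>\lambda_c$ we have $\mu_*=0$. At $T>0$ the left side of (9) is continuous in $\lambda$. So at $\lambda=\lambda_c$, Eq. (9) holds with $\mu_*$ replaced by zero.

### A. Critical coupling

Suppose that $m_*=0$ and $a\ge C\Delta^{1-s}$ with $C$ large. Then Lemma 1 applies with $R=4\Delta$ and $y=1/2$, and gives $\mu_R(1/2)\ge2\Delta$. But by (G), $\mu_R(y)$ is at most its value $\Delta/\sqrt{1-y}$ for a free spin, which is $\sqrt2\,\Delta$ here. This contradiction proves $\lambda_c^2\le C\Delta^{1-s}$.

Suppose instead that $m_*>0$. Take $h=0$ and $\ell=1/T=4/\Delta$, and put $x=\lambda^2\Delta^{s-1}$. Relative to a free spin, a path has weight proportional to $e^{-V}$, where

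$$V=\tfrac12\iint K_T(t-t')\,[1-\sigma(t)\sigma(t')]\,dt\,dt'\ge0 .$$

The free spin has $\chi_T\le1/\Delta$ and $1-\langle\sigma(0)\sigma(t)\rangle_{\rm free}\le2\Delta|t|$. Thus $\langle V\rangle_{\rm free}\le Cx$. Since $\chi_T=T\langle M^2\rangle$, Jensen's inequality gives $\chi_T\le e^{Cx}/\Delta$. Now (9) yields $4\le e^{Cx}(2+Cx)$, so $x\ge c$. This proves $\lambda_c^2\ge c\Delta^{1-s}$.

For $\lambda<\lambda_c$, Eq. (8) holds with $z=y$, uniformly near $\lambda_c$. At fixed $h>0$, $m$ is continuous in $\lambda$ (Appendix A). So the same bound holds at $\lambda_c$, and it forces $m_*(\lambda_c)=0$.

Now let $T\to0$ in (9). For $\ell\ge1$ and $\lambda$ near $\lambda_c$,

$$\chi+\ell m^2\ge(\mu_*+C_2\ell^{-s})^{-1}.$$

Choose $\ell^{-s}=(2+2C_2)^\kappa(\mu_*+m^{2\kappa})$. This is allowed when $\mu_*$ and $m$ are small. The right side is then at least $\ell^s/(1+C_2)$, and $\ell m^2$ is at most half of that. Therefore

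$$1/\chi\le C(\mu_*+m^{2\kappa}).\tag{10}$$

At $\lambda_c$ this holds with $\mu_*$ replaced by zero. Hence $\mu\le1/\chi\to0$ as $h\downarrow0$, so $\mu_*(\lambda_c)=0$. This completes (i).

By monotonicity in $h$ and continuity in $\lambda$ at fixed $h>0$, both $\mu_*$ and $m$ are small in a neighbourhood of $(\lambda,h)=(\lambda_c,0)$. So (10) holds throughout such a neighbourhood.

### B. Interacting regime, $1/2<s<1$

For $\lambda\le\lambda_c$, Eq. (8) gives $1/\chi\ge\mu\ge cm^{2\kappa}$. In the localized phase this argument fails when $m$ is close to $m_*$, because $\mu$ vanishes there. The following lemma, proved in Appendix C, covers that case too.

**Lemma 3.** For $s>1/2$ and all $m\in(m_*,1)$, $\chi\le Cm^{-2\kappa}$, where $C$ depends only on $s$ and $a$.

Together with $1/\chi\ge\mu\ge\mu_*$ and (10), this gives the first relation in (4). The second follows from $h=\int_{m_*}^m dm'/\chi(m')$. Since $2\kappa+1=(1+s)/(1-s)$, part (ii) is proved.

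### C. Mean-field regime, $s\le1/2$

At $\lambda_c$, Eq. (8) gives $h\ge cm^3$ for $s<1/2$ and $h\ge cm^3/\ln^4(2/m^2)$ for $s=1/2$. In the latter case (10) also gives $h\le m/\chi\le Cm^3$. These bounds imply (iv).

## IV. Finite temperature

Let $1/2<s<1$ and $\lambda=\lambda_c$. Appendix D shows that $m_T(h)\le m(h)$ for $h>0$. By (8), $m(h)\le Ch^{(1-s)/(1+s)}$ for all $h>0$. Put $\Xi=T^{(1+s)/2}M$. Integrating the bound on $m_T$ gives, in zero field,

$$\ln\langle e^{x\Xi}\rangle\le C|x|^{2/(1+s)}\qquad(x\in\mathbb R).\tag{11}$$

Hence $T^s\chi_T=\langle\Xi^2\rangle\le C$. Equation (9) with $h=0$ and $\ell=1/T$ gives $\langle\Xi^2\rangle\ge c$.

By (LY) and $\ln(1+u)\ge u-u^2/2$,

$$\ln\langle e^{x\Xi}\rangle\ge\frac{x^2}2\langle\Xi^2\rangle-\frac{x^4}{24}\big(3\langle\Xi^2\rangle^2-\langle\Xi^4\rangle\big).$$

Since $2/(1+s)<2$, comparison with (11) at a large fixed $x$ shows that $3\langle\Xi^2\rangle^2-\langle\Xi^4\rangle\ge c$. This proves (iii).

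## V. Discussion and Conclusions

The RG inequality (7) holds at any coupling strength and needs no expansion in $1-s$ or $s-1/2$. Its consequences compare with the estimates of Ref. [10] as follows:

- The scaling $\lambda_c^2\asymp\Delta^{1-s}$ holds for all $0<s<1$.
- The formula $\delta=(1+s)/(1-s)$ is exact for $1/2\le s<1$, with no logarithmic correction when $s>1/2$. It fails for $s<1/2$, where (iv) gives $m\le Ch^{1/3}$, which is already the mean-field law.
- For $1/2<s<1$, the equation of state near the transition is fixed, up to constants, by $\mu_*$ on the delocalized side and by $m_*$ on the localized side.
- In the same range, if either of the exponents in $m_*\sim(\lambda-\lambda_c)^\beta$ and $\chi(0^+)\sim(\lambda-\lambda_c)^{-\gamma'}$ exists, so does the other, and $\beta=\gamma'(1-s)/(2s)$. This is Widom's relation.

Several questions remain open. We have not computed $\beta$, for which no closed form is known [11], nor shown that the susceptibility exponents on the two sides agree. The power of the logarithm at $s=1/2$ is not expected to be optimal. For $s<1/2$ we have not rederived the reverse bound $m\ge ch^{1/3}$, which is classical on the lattice [24]. The ohmic point and real-time relaxation lie outside the present analysis.

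## APPENDIX A: Zero-temperature limit and flow inequality

The limit $p=\lim_{T\to0}T\ln Z_T$ exists by the usual argument: cutting the ring into arcs of length $\ell$ changes the interaction energy by $O(\ell^{-s})$ per unit length. By (LY), $T\ln[Z_T(h)/Z_T(0)]$ is analytic for $\operatorname{Re}h>0$, and its real part is at most $|h|$. By Vitali's theorem it converges there together with all its derivatives.

Changing the kernel from $K$ to $K'$ changes $p$ by at most $\frac12\|K-K'\|_1$. By convexity, $m=p'$ is therefore continuous in $\lambda$ at fixed $h>0$.

The magnetization lies between those of a free spin in the fields $h$ and $h+\int K$. The lower bound is (G). The upper bound follows from the FKG inequality [25], because $\sigma\sigma'-\sigma-\sigma'=(1-\sigma)(1-\sigma')-1$ is decreasing. Hence $m<1$, and $m\to1$ as $h\to\infty$. With concavity, this gives $\chi>0$.

We need one further consequence of (LY). Put $u=h^2$. Then

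$$\frac{m_T}h=S(u)=2T\sum_j\frac1{u+\theta_j^2}.$$

The Cauchy–Schwarz inequality gives $2S'^2\le SS''$, so $1/S$ is concave. Letting $T\to0$, we find for every admissible kernel that

$$\Phi(u)=\sqrt u\,/\,m(\sqrt u)\quad\text{is concave on }(0,\infty).\tag{A1}$$

To derive (6), differentiate the Legendre transform at $T>0$ and fixed $y$:

$$\partial_\rho F=\int_0^{1/T}w_{\rho,T}(t)\,\langle\sigma(0)\sigma(t)\rangle\,dt .$$

The periodized function $w_{\rho,T}$ has integral one and is at most $W(\rho)+T$. By (G), $\langle\sigma(0)\sigma(t)\rangle-y$ is nonnegative, and its integral is $\chi_{\rho,T}$. Therefore

$$0\le\partial_\rho F-y\le(W(\rho)+T)\,\chi_{\rho,T}(y).$$

For $\rho\ge R$ and $y>y_*(R)$ we have $\chi_{\rho,T}(y)\le1/\mu_{R,T}(y)$, which stays bounded as $T\to0$. Integration over $\rho$ and dominated convergence give (6).

## APPENDIX B: Renormalization procedure

*Proof of Lemma 1.* Fix $y_b\in(y_*,1)$ and put $Y(R)=y_b+C_1W(R)/R$. Note that $W(R)/R\propto R^{1/\kappa}$ and $\int_0^RW(\rho)\,d\rho/\rho=sW(R)$.

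Call $R$ *good* if $\mu_R(y)\ge R/2$ whenever $Y(R)\le y<1$. Every $R\le2\mu(y_b)$ is good by monotonicity.

Suppose that all $\rho\le R/2$ are good and that $Y(R)<1$. Put $y_1=Y(R/2)$ and $y_2=Y(R)$, so that $y_2-y_1=8W(R)/R$. For $\rho\le R$,

$$1/\chi_\rho(y_1)\ge\mu_\rho(y_1)\ge\mu_{\rho/2}(y_1)\ge\rho/4 .$$

So the error in (6) between $0$ and $R$ is at most $4W(R)$ at $y_1$. It is nonnegative at $y_2$. Since $F_R$ is convex and $F_0$ is nondecreasing,

$$\mu_R(y_2)\ge\frac{F_R(y_2)-F_R(y_1)}{y_2-y_1}\ge R-\frac{4W(R)}{y_2-y_1}=\frac R2 .$$

Thus $R$ is good, and by induction so is every $R\le a$.

For $y\ge Y(R)$ we now have $\chi_\rho(y)\le2/\rho$ for all $\rho\le R$. The error in (6) is then at most $2W(R)$. Finally let $y_b\downarrow y_*$. ∎

*Proof of Lemma 2.* Put $\bar\mu=\mu(y)$, $g=g(z)$ and

$$\vartheta=\Big(\frac{g^{1-s}}{a\epsilon}\Big)^{1/(1+2s)},\qquad R=\frac{\bar\mu y}{\vartheta z}.$$

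Choose $g_0\le1$ so small that $\vartheta\le\min(1/100,1/C_1)$. From $z\ge\epsilon y$ and $\bar\mu^{1/\kappa}=g^{1/\kappa}z$ we get

$$(R/a)^{1/s}\le\Big(\frac{\bar\mu}{a\epsilon\vartheta}\Big)^{1/s}=\vartheta^2\bar\mu z\le1 .$$

Hence $R\le a$, $2W(R)\le\vartheta^2\bar\mu z$ and $C_1W(R)/R<\vartheta z$.

Write $y_x=y_*+xz$. Lemma 1 applies at $y_x$ for $x\ge\vartheta$. Take difference quotients of the convex functions $F_R$ and $F_0$ over $[y_x,y_{x+\vartheta}]$. Provided $y_{x+\vartheta}<1$, this gives

$$\mu_R(y_x)\le R+\mu(y_{x+\vartheta})+\vartheta\bar\mu,\qquad\mu_R(y_{x+\vartheta})\ge R+\mu(y_x)-\vartheta\bar\mu .\tag{B1}$$

Define

$$b_1=R-\vartheta\bar\mu,\qquad b_2=R+(1+\vartheta)\bar\mu,\qquad b_3=R+(2+31\vartheta)\bar\mu .$$

By (B1) with $x=\vartheta$ and $x=1-\vartheta$, we have $\mu_R(y_{2\vartheta})\ge b_1$ and $\mu_R(y_{1-\vartheta})\le b_2$.

Now use the function $\Phi$ of (A1) for the kernel $K_R$. For $y',b>0$, the inequality $\Phi(y'b^2)\le b$ is equivalent to $m_R(b\sqrt{y'})\ge\sqrt{y'}$. This in turn means that $y'<1$ and $\mu_R(y')\le b$. Likewise, $\mu_R(y')\ge b$ implies $\Phi(y'b^2)\ge b$. Put

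$$u_1=y_{2\vartheta}b_1^2,\qquad u_2=y_{1-\vartheta}b_2^2,\qquad u_3=y_{2+\vartheta}b_3^2 .$$

Then $\Phi(u_1)\ge b_1$ and $\Phi(u_2)\le b_2$.

We have $0<b_1\le R\le b_2\le b_3\le R(1+3\vartheta z/y)$ and $y_{2+\vartheta}\le3y$. Consequently

$$u_2-u_1\ge R^2z(1-3\vartheta),\qquad0<u_3-u_2\le R^2z(1+23\vartheta).$$

So $(u_3-u_2)/(u_2-u_1)\le1+27\vartheta$. Concavity of $\Phi$ gives

$$\Phi(u_3)\le b_2+(b_2-b_1)(1+27\vartheta)\le b_3 .$$

Hence $y_{2+\vartheta}<1$ and $\mu_R(y_{2+\vartheta})\le b_3$. The second inequality in (B1), with $x=2$, now gives $\mu(y_*+2z)\le(2+32\vartheta)\bar\mu$. This is (7). ∎

## APPENDIX C: Susceptibility in the localized phase

We prove Lemma 3. The plan is to increase $R$, without losing much susceptibility, until $m$ is well separated from $m_*(R)$. The Proposition then applies.

A *state* is a quadruple $(R,m,\bar\mu,\bar\chi)$ with $h_R(m)\ge\bar\mu m>0$ and $\chi_R(m)\ge\bar\chi>0$. Put $q=\bar\mu\bar\chi$ and $q_*=1/32$.

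**Stopping rule.** Suppose $q\ge q_*$. The function $h_R$ is convex by (GHS), so $m-m_*(R)\ge h_R\chi_R\ge q_*m$. Hence $y-y_*(R)\ge q_*y$. The Proposition, applied to $K_R$ with amplitude $a'$, gives

$$\bar\chi\le1/\mu_R\le Cm^{-2\kappa}.\tag{C1}$$

**One step.** Suppose $q<q_*$. Put $B=3^{1/(1-s)}>9$ and

$$d=\frac{qm}6,\qquad R'=R+4\bar\mu,\qquad\eta=\frac{W(R')}{\bar\mu m^2},\qquad e=4q+144B\eta .$$

Assume for now that $R'\le a$ and $e\le1$. On $[m-3d,m]$ we have $h_R'\le1/\bar\chi$, so $h_R\ge\bar\mu m/2$ there. There are two cases.

(a) Some $\rho\in[R,R']$ has $\chi_\rho(m-3d)\ge B\bar\chi$. Then $(\rho,\,m-3d,\,\bar\mu/2,\,B\bar\chi)$ is a state.

(b) Otherwise, (GHS) gives $\chi_\rho\le B\bar\chi$ on $[m-3d,m]$ for all $\rho\in[R,R']$. By (6), for $m'$ in this interval,

$$0\le\Gamma_{R'}(m')-\Gamma_R(m')-2\bar\mu m'^2\le E,\qquad E=2BqW(R').$$

Take the first difference over $[m-3d,m-2d]$ and the second difference over $[m-2d,m]$. Since $\Gamma'$ and $\Gamma''$ are nondecreasing,

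$$h_{R'}(m-2d)\ge\tfrac12\bar\mu m+4\bar\mu(m-3d)-E/d=\bar\mu m\big(\tfrac92-2q-12B\eta\big)\ge4\bar\mu m,$$

$$1/\chi_{R'}(m-2d)\le1/\bar\chi+4\bar\mu+2E/d^2=(1+e)/\bar\chi .$$

So $(R',\,m-2d,\,4\bar\mu,\,\bar\chi/(1+e))$ is a state.

In both cases $q$ at least doubles.

**Iteration.** Take $m_0\in(m_*,1)$, and start from $R=0$, $m=m_0$, $\bar\mu=\mu(m_0^2)$ and $\bar\chi=\chi(m_0)$. We may assume $\chi(m_0)\,m_0^{2\kappa}\ge N$, where $N$ is a large constant depending on $s$ and $a$; otherwise there is nothing to prove. We show by induction that $R'\le a$ at every step and that the values of $e$ sum to at most $1/2$.

Consider a state with $q<q_*$, reached after $j$ steps of type (a) and any number of type (b). The values of $q$ so far sum to at most $2q_*$. With the induction hypothesis this gives

$$m\ge m_0/2,\qquad\bar\chi\ge B^j\chi(m_0)/2 .\tag{C2}$$

The ratio $t=R'/\bar\mu$ starts at $4$. It becomes at most $2t+4$ after a step (a), and $t/4+4$ after a step (b). Thus $t\le6\cdot3^j$.

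Using $\bar\mu=q/\bar\chi$ and $B^{1/\kappa}=3^{1/s}$, we obtain

$$R'\le\frac{12q}{\chi(m_0)}\le\frac1N,\qquad\eta\le C\,\frac{3^{j/s}\bar\mu^{1/\kappa}}{m_0^2}\le C\Big(\frac qN\Big)^{1/\kappa}.$$

Since $q$ grows geometrically, the values of $e$ up to and including this step sum to at most $8q_*+CN^{-1/\kappa}$. For large $N$ this is at most $1/2$, and $R'\le a$. The induction closes.

The process reaches $q\ge q_*$ after finitely many steps, and (C2) still holds at the final state. Then (C1) gives $\chi(m_0)\le Cm_0^{-2\kappa}$. ∎

## APPENDIX D: Comparison of rings of different lengths

*Proof of Eq. (9).* Consider a finite Ising ferromagnet with couplings $J_{jk}$ and fields $h_j\ge0$, and a set of sites $I$ containing $i$. The Simon–Lieb inequality [26], with the field represented by a ghost spin, reads

$$\langle\sigma_i\rangle\le\sum_{j\in I}\langle\sigma_i\sigma_j\rangle_I\Big[h_j+\sum_{k\notin I}\tanh(J_{jk})\,\langle\sigma_k\rangle\Big].$$

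Here $\langle\cdot\rangle_I$ has zero field and keeps only the couplings inside $I$.

Apply this to the discretized ring at temperature $T/n$, with field $h'>0$ and magnetization $m'$. Let $I$ be an arc of length $\ell$. Multiply by $\varepsilon$, sum over $i\in I$, and let $\varepsilon\to0$.

Since $K_{T/n}\le K_T$, property (G) bounds $\varepsilon\sum_i\langle\sigma_i\sigma_j\rangle_I$ in the limit by $\chi_T(h)+\ell m_T(h)^2$, for any $h\ge0$. The two nearest-neighbour bonds leaving $I$ contribute at most $2$ to $\sum\tanh J_{jk}$. The remaining bonds contribute at most $\int_I\int_{\mathbb R\setminus I}K\le C\lambda^2\ell^{1-s}$. Therefore

$$\ell m'\le\big[\chi_T(h)+\ell m_T(h)^2\big]\big[\ell h'+m'(2+C\lambda^2\ell^{1-s})\big].$$

Divide by $\ell m'$, let $n\to\infty$, and then let $h'\downarrow0$. ∎

*Proof that $m_T\le m$.* It suffices to prove $m_T\le m_{T/2}$ for the discretized rings and iterate. We use duplicated variables, as in Ref. [27].

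Regard the long ring as two copies $\sigma^1,\sigma^2$ of the sites of the short one. Let $J^\parallel\ge0$ be its couplings within a copy and $J^\times\ge0$ its couplings between copies. The short ring has couplings $J=J^\parallel+J^\times$. A bond joining the two copies of one site is treated as a crossed loop.

Let $A=\{i:\sigma_i^1=\sigma_i^2\}$, and write $Z_A$ for Ising partition functions on $A$. For two independent short rings, the set $A$ has weight

$$P(A)\propto Z_A(2J,2h)\,Z_{A^c}(2J,0).$$

For the long ring this weight is multiplied by

$$\pi(A)=\frac{Z_{A^c}(2J^\parallel-2J^\times,0)}{Z_{A^c}(2J,0)}.$$

In the random-cluster representation on $A^c$, with parallel and crossed bonds kept distinct, $\pi(A)$ is the probability that no open cycle contains an odd number of crossed bonds. This is a decreasing event, and the random-cluster measure increases with the graph. Hence $\pi$ is increasing in $A$.

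In both systems the conditional mean of $(\sigma_i^1+\sigma_i^2)/2$ given $A$ is $\mathbf 1\{i\in A\}\langle\sigma_i\rangle_{A,2J,2h}$. By Griffiths' inequalities this function is increasing in $A$, and $\ln P(A)$ is supermodular. The FKG inequality [25] then shows that reweighting by $\pi$ cannot decrease its mean. ∎
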